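\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\ddc}{dd^c}
\newcommand{\ul}{\underline}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rmax}{\widetilde{\max}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A Nakai-Moishezon Criterion on Hermitian Manifolds]
{A Nakai-Moishezon Criterion for a Monge-Amp\`ere Type Equation on Hermitian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give necessary and sufficient conditions for the solvability of Donaldson's equation on an arbitrary closed Hermitian manifold. They are integral inequalities on the manifold and on its subvarieties. Under the inequality on the manifold alone, we construct a unique solution which is smooth outside an analytic set. For metrics satisfying a $\partial\bar\partial$-closedness condition this inequality always holds, and we obtain non-K\"ahler versions of the conjectures of Lejmi-Sz\'ekelyhidi and Datar-Mete-Song.
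\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected complex manifold of dimension $n\geq 2$ with two Hermitian metrics $\chi$ and $\omega$. Write $\ddc=\sqrt{-1}\partial\bar\partial$ and $\chi_u=\chi+\ddc u$. Given a smooth function $\psi>0$, we ask when there are a function $u$ and a constant $b$ such that
\[ \chi_u^n=e^b\psi\,\chi_u^{n-1}\wedge\omega,\quad \chi_u>0 \quad\mbox{on $M$}. \]
For a positive $(1,1)$ form $A$, let $y_1\leq\dots\leq y_n$ be the eigenvalues of $\omega$ with respect to $A$, and put
\[ F(A)=y_1+\dots+y_n,\qquad P(A)=y_2+\dots+y_n. \]
Since $\omega$ is arbitrary we may absorb $\psi$ into it. The equation becomes
\begin{equation}\label{J}
F(\chi_u)=c,\quad \chi_u>0,
\end{equation}
where the constant $c$ is one of the unknowns.

For K\"ahler metrics this is the $J$-equation of Donaldson~\cite{Do} and X.~X.~Chen~\cite{XC}. Song and Weinkove~\cite{SW} proved that it is solvable exactly when some $\ul u$ satisfies the cone condition $P(\chi_{\ul u})<c$. Lejmi and Sz\'ekelyhidi~\cite{LS} conjectured that this is equivalent to inequalities between intersection numbers on subvarieties. G.~Chen~\cite{GC} proved a uniform version of their conjecture, Datar and Pingali~\cite{DaP} the projective case, and Song~\cite{So} the general case. When the inequalities fail, Datar, Mete and Song~\cite{DMS} predicted a unique singular solution with a smaller constant. See \cite{FM,Fu,Liu,Mu} for recent work on that conjecture. All of these results concern K\"ahler metrics.

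On Hermitian manifolds, Guan and Li~\cite{GL} derived gradient and second order estimates for \eqref{J} from a subsolution, and left aside the existence question on closed manifolds. Existence theorems and more general estimates were obtained by Sun~\cite{Sun} and Sz\'ekelyhidi~\cite{Sz}. Guo and Song~\cite{GS} showed that solvability is equivalent to the cone condition at the level of the {\em sup-slope} $\inf_u\max_M F(\chi_u)$. In each case one must first find a function satisfying a pointwise differential inequality. Our purpose is to replace this assumption by integral conditions on subvarieties.

By a {\em subvariety} we mean an irreducible analytic subset of positive dimension. A {\em Gauduchon form} on a compact complex manifold of dimension $p$ is a smooth positive definite $(p-1,p-1)$ form $G$ with $\ddc G=0$. Such forms always exist \cite{Ga}. For $\Phi=F$ or $P$, define a volume form pointwise by
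\[ \Phi^*(G)=\inf_{A>0}\Phi(A)\,A\wedge G. \]
For instance, if $A\wedge G=\sum G_iA_{i\bar i}\,dV$ in an $\omega$-unitary frame, then $F^*(G)=(\sum\sqrt{G_i})^2dV$. We define two slopes
\begin{equation}\label{slopes}
\zeta(M)=\sup_G\frac{\int_M F^*(G)}{\int_M\chi\wedge G},\qquad
\zeta'(M)=\sup_G\frac{\int_M P^*(G)}{\int_M\chi\wedge G},
\end{equation}
where $G$ runs over the Gauduchon forms. Clearly $0<\zeta'(M)\leq\zeta(M)\leq\max F(\chi)$. For a subvariety $Y$, define $\zeta(Y)$ by the first formula on a resolution of $Y$, using the pullbacks of $\chi$ and $\omega$. For a curve it is $\int_Y\omega/\int_Y\chi$.

\begin{theorem}\label{thm1}
Equation~\eqref{J} has a smooth solution if and only if
\begin{equation}\label{gap}
\zeta'(M)<\zeta(M)
\end{equation}
and $\zeta(Y)<\zeta(M)$ for every subvariety $Y\neq M$. In this case $c=\zeta(M)$.
\end{theorem}

No assumption is made on the torsion, and no uniformity in $Y$ is required. Condition \eqref{gap} alone gives a canonical solution. We write $T_{ac}$ for the absolutely continuous part of a positive current $T$.

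\begin{theorem}\label{thm2}
Assume \eqref{gap}. There is exactly one positive current $T=\chi+\ddc u$ with $F(T_{ac})\leq\zeta(M)$ almost everywhere. Outside a proper analytic subset of $M$, it is a smooth Hermitian metric and satisfies $F(T)=\zeta(M)$.
\end{theorem}

The criterion becomes numerical when
\begin{equation}\label{closed}
\ddc\chi=\ddc\omega=0,\qquad \ddc(\chi^2)=\ddc(\chi\wedge\omega)=0.
\end{equation}
This is a version for two metrics of a condition of Guan and Li~\cite{GL10}. It holds if $\chi$ is K\"ahler and $\omega$ is pluriclosed. It also holds for any two Gauduchon metrics on a surface, and for products of these with K\"ahler metrics. Under \eqref{closed} the numbers
\[ \mu(Y)=\frac{p\int_Y\chi^{p-1}\wedge\omega}{\int_Y\chi^p},\qquad p=\dim Y, \]
do not change when $\chi$ is replaced by $\chi_u$.

\begin{theorem}\label{thm3}
Assume \eqref{closed}. Then \eqref{gap} holds, and hence so does the conclusion of Theorem~\ref{thm2}. Equation~\eqref{J} has a smooth solution if and only if $\mu(Y)<\mu(M)$ for every subvariety $Y\neq M$.
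\end{theorem}

We also determine, for arbitrary metrics, when a subsolution in the sense of \cite{GL} exists with strict inequality.

\begin{theorem}\label{thm4}
Let $c>0$. There is $\ul u\in C^\infty(M)$ with $\chi_{\ul u}>0$ and $F(\chi_{\ul u})<c$ if and only if $\zeta(Y)<c$ for all subvarieties $Y\subseteq M$. Consequently the sup-slope equals $\max_{Y\subseteq M}\zeta(Y)$, and the maximum is attained.
\end{theorem}

We do not prove that \eqref{gap} is automatic for general Hermitian metrics, and it remains a hypothesis in Theorem~\ref{thm2}. By Theorem~\ref{thm1} it is necessary for smooth solvability. It is visibly open under $C^0$ perturbations of $\chi$ and $\omega$. It therefore holds near any pair satisfying \eqref{closed}, with no restriction on derivatives. An example is the original equation with K\"ahler metrics and any $\psi$ for which $\log\psi$ has small oscillation. The K\"ahler case of Theorem~\ref{thm3} is not claimed as new, but our proof does not use the results of \cite{GC,DaP,So}.

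The main point of the argument is that Demailly's approximation by Bergman kernels preserves upper bounds for $F$ and $P$. Together with a duality argument, this turns inequalities for the slopes into subsolutions with poles along analytic sets. Neither step needs a closed form.

In Section~\ref{sec2} we prove the duality, and in Section~\ref{sec3} the approximation result. Section~\ref{sec4} contains the {\em a priori} estimates, for subsolutions which may have poles. Theorems~\ref{thm1}, \ref{thm2} and \ref{thm4} are proved in Section~\ref{sec5}, and Theorem~\ref{thm3} in Section~\ref{sec6}.

\section{Preliminaries}\label{sec2}

In an $\omega$-unitary frame $F(A)=\tr A^{-1}$, while $P(A)$ is the maximum of $\tr(\Pi A^{-1})$ over orthogonal projections $\Pi$ of rank $n-1$. Hence $\Phi=F$ or $P$ is convex, decreasing and homogeneous of degree $-1$ in $A$. As a function of $A^{-1}$ it is convex and increasing. Moreover
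\begin{equation}\label{lower}
\Phi(A)\leq c\quad\mbox{implies}\quad A\geq\omega/c.
\end{equation}
We set $\Phi(A)=+\infty$ if $A$ is not positive definite.

We shall use three standard constructions.

(a) The regularized maximum $\rmax$ with parameter $\eta>0$ \cite[I.5.18]{DeB} is smooth, convex and increasing, and commutes with adding a common number to all arguments. It lies between $\max$ and $\max+\eta$, and ignores any argument which is at least $2\eta$ below another. If $v=\rmax(u_j)$, then $\chi_v$ dominates a convex combination of the $\chi_{u_j}$, so $\Phi(\chi_v)\leq\max\Phi(\chi_{u_j})$. Unless stated otherwise, $\eta=1$.

(b) For a proper analytic subset $Z$ of a compact complex manifold there is a quasi-plurisubharmonic (quasi-psh) function $\psi_Z\leq0$ such that $e^{\psi_Z}$ is smooth and vanishes exactly on $Z$; see \cite[Lemma 2.1]{DP}.

(c) If $\pi:\tilde M\to M$ is a composition of blow-ups with smooth centers, there are an effective exceptional $\mathbb R$-divisor $E$, a smooth closed form $\theta$ and a quasi-psh function $\phi_E$ such that
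\[ \pi^*\omega-\theta>0,\qquad \theta+\ddc\phi_E=[E]. \]
For each subvariety $Y$ we fix such a $\pi$ which is an embedded resolution, and denote the smooth strict transform by $\tilde Y$.

In this section and the next, $N$ is either $M$ or some $\tilde Y$, and $p=\dim N$. We omit $\pi^*$, so $\chi$ and $\omega$ are semipositive on $N$ and positive outside a proper analytic set. We allow $\Phi=P$ only when $N=M$. Let $\cS_c(\Phi)$ be the set of quasi-psh functions $u$ on $N$ with $\chi_u\geq0$ and $\Phi((\chi_u)_{ac})\leq c$ almost everywhere.

The next lemma uses the Hahn-Banach method of Lamari~\cite{La}. Tosatti~\cite[Proposition 2.3]{To} proved a similar statement for the Monge-Amp\`ere operator.

\begin{lemma}\label{dual}
For $c>0$, the set $\cS_c(\Phi)$ is nonempty if and only if
\begin{equation}\label{dualineq}
\int_N\Phi^*(G)\leq c\int_N\chi\wedge G\quad\mbox{for all Gauduchon forms $G$}.
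\end{equation}
\end{lemma}

\begin{proof}
At a point where $\omega>0$, the set $\{\Phi\leq c\}$ is closed, convex and stable under adding semipositive forms. The infimum of $A\wedge G$ over this set is $\Phi^*(G)/c$. So the set is defined by the inequalities $A\wedge G\geq\Phi^*(G)/c$ for $G>0$.

Let $\mathcal C$ be the set of positive $(1,1)$ currents $T$, not necessarily closed, such that $\langle T,G\rangle\geq c^{-1}\int\Phi^*(G)$ for all smooth $G>0$. It is convex and weakly closed. Multiplying $G$ by positive functions and using a countable dense family of $G$, we see that $T\in\mathcal C$ if and only if $\Phi(T_{ac})\leq c$ almost everywhere. Since $\langle\chi_u,G\rangle=\langle\chi,G\rangle$ for Gauduchon forms, \eqref{dualineq} is necessary.

Conversely, assume \eqref{dualineq}. For any smooth $G>0$ we have
\begin{equation}\label{support}
\inf_{T\in\mathcal C}\langle T,G\rangle=c^{-1}\int\Phi^*(G).
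\end{equation}
Indeed, one patches nearly minimizing forms $A$ on $\{\omega>0\}$ by a partition of unity. The result is bounded because $G>0$.

Fix a Gauduchon form $G_0$. Let $V$ be a finite dimensional space of smooth real $\ddc$-closed $(p-1,p-1)$ forms containing $G_0$. The image of $\mathcal C$ in $V^*$ is closed, as a bound on $\langle T,G_0\rangle$ bounds the mass of $T$. Suppose that it misses the image of $\chi$. Then there are $G_1\in V$ and $\eps>0$ with $\langle T-\chi,G_1\rangle\geq2\eps$ on $\mathcal C$. We have $G_1\geq0$, since $\mathcal C$ is stable under adding positive currents. For small $s>0$, the form $G=G_1+sG_0$ is Gauduchon and $\langle T-\chi,G\rangle\geq\eps$ on $\mathcal C$. This contradicts \eqref{dualineq} and \eqref{support}.

Thus the compact sets $\{T\in\mathcal C:T=\chi\mbox{ on }V\}$ are nonempty. They have the finite intersection property, so they have a common element $T$. Then $T-\chi$ annihilates all smooth $\ddc$-closed forms. By the duality of Bott-Chern and Aeppli cohomology, $T=\chi+\ddc u$ for a distribution $u$, and $u\in\cS_c(\Phi)$.
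\end{proof}

So each slope is the least $c$ for which the corresponding $\cS_c(\Phi)$ is nonempty. In particular $\zeta(Y)$ does not depend on the resolution, because the sets $\cS_c(F)$ are identified by modifications.

\section{Regularization of subsolutions}\label{sec3}

Fix a Hermitian metric $g$ on $N$.

\begin{proposition}\label{reg}
Let $u\in\cS_c(\Phi)$, and assume that $\chi_u$ dominates a positive multiple of $g$. For every $\eps>0$ there are a proper analytic set $Z$, possibly empty, and $v\in C^\infty(N\setminus Z)$ tending to $-\infty$ at $Z$, such that:
\begin{enumerate}
\item on $N\setminus Z$, $\Phi(\chi_v)\leq c+\eps$ and $\chi_v$ dominates a positive multiple of $g$;
\item $u(x)-\eps\leq v(x)\leq\sup_{B(x,\eps)}u+\eps$ for all $x$;
\item after pulling back by a composition of blow-ups with smooth centers, $v$ is locally the sum of a smooth function and $k^{-1}\log|s|^2$, with $s$ holomorphic and $k>0$.
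\end{enumerate}
\end{proposition}

The construction is Demailly's \cite{De}. To control $\Phi$ we add the following consequence of H\"ormander's estimate, which is a complex analogue of the Brascamp-Lieb variance inequality.

\begin{lemma}\label{bergman}
Let $\omega>0$ have constant coefficients on $\mathbb C^p$. Let $\varphi$ be plurisubharmonic near the closure of a ball $B$, with $\Phi((\ddc\varphi)_{ac})\leq c$ almost everywhere. Let $K$ be the Bergman kernel, on the diagonal, of the holomorphic functions in $L^2(B,e^{-k\varphi})$. Then $\Phi(k^{-1}\ddc\log K)\leq c$ on $\{K>0\}$.
\end{lemma}

\begin{proof}
Assume first that $\varphi$ is smooth, and put $H=\ddc\varphi>0$. Fix $x\in B$ and let $e$ be the reproducing kernel at $x$, normalized to have norm one. Thus $|e(x)|^2=K(x)$.

Let $\ell$ be a nonzero affine function with $\ell(x)=0$. For holomorphic $h$ we have $\langle h,\bar\ell e\rangle=\langle h\ell,e\rangle=0$. Hence $\bar\ell e$ is the solution of least norm of $\bar\partial w=e\,d\bar\ell$, and H\"ormander's estimate gives
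\[ \|\ell e\|^2=\|\bar\ell e\|^2\leq\frac1k\int_B|d\ell|_H^2\,|e|^2e^{-k\varphi}. \]
On the other hand, the form $\beta=\ddc\log K(x)$ satisfies
\[ \beta(\xi,\bar\xi)=\sup_{h(x)=0}\frac{|dh_x(\xi)|^2}{K(x)\|h\|^2}\geq\frac{|d\ell(\xi)|^2}{\|\ell e\|^2}. \]
That is, $|d\ell|_\beta^2\leq\|\ell e\|^2$. As $\ell$ is arbitrary,
\[ (\beta/k)^{-1}\leq\int_BH^{-1}\,|e|^2e^{-k\varphi}. \]
The right side is an average with respect to a probability measure. Since $\Phi$ is convex and increasing in the inverse matrix, $\Phi(\beta/k)\leq c$.

In general, the mollifications of $\varphi$ satisfy the same bound by convexity, and they decrease to $\varphi$. By Montel's theorem and Fatou's lemma their kernels decrease to $K$. The bound passes to the weak limit because $\{\Phi\leq c\}$ is closed and convex.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reg}]
Replacing $\omega$ by $\omega+sg$ increases $\Phi((\chi_u)_{ac})$ by $O(s)$, so we may assume $\omega>0$. The lower bound in (1) will then follow from \eqref{lower}.

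Fix a finite atlas of relatively compact charts. For small $r$ choose finitely many coordinate balls $B_j=B(a_j,3r)$ such that the balls $B(a_j,r)$ cover $N$. Below, $C$ is independent of $r$ and $k$, and $C_r$ is independent of $k$. In coordinates $z$ centered at $a_j$ put
\[ q_j=\sum\chi_{\alpha\bar\beta}(a_j)z_\alpha\bar z_\beta+Cr|z|^2, \]
so that $\chi\leq\ddc q_j\leq\chi+Cr\omega$ near $\bar B_j$. Let $K_j$ be the Bergman kernel of $B_j$ with weight $e^{-k(u+q_j)}$, and set $u_j=k^{-1}\log K_j-q_j$. Freezing $\omega$ at $a_j$ and using Lemma~\ref{bergman} and \eqref{lower}, we get
\begin{equation}\label{local}
\Phi(\chi_{u_j})\leq c+Cr\quad\mbox{on }\{K_j>0\}.
\end{equation}

We next compare $u_i$ and $u_j$ at a point $x\in\bar B(a_i,2r)\cap\bar B(a_j,2r)$. There is a ball $D\subset B_i\cap B_j$ centered at $x$ of radius $r/C$. By Taylor's formula, $q_j-q_i=2\operatorname{Re}h+O(r^3)$ on $D$ with $h$ holomorphic. If $K_i(x)>0$, let $e_i$ be the normalized reproducing kernel of $B_i$ at $x$. Let $\vartheta$ be a cutoff function supported in $D$ and equal to $1$ on $\frac12D$. Solve
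\[ \bar\partial w=e_i\,e^{kh}\,\bar\partial\vartheta\quad\mbox{on }B_j \]
by H\"ormander's theorem, with weight $k(u+q_j)+p\log|z-x|^2+|z|^2$. Then $w(x)=0$, and $\vartheta e_ie^{kh}-w$ is holomorphic on $B_j$ with squared norm at most $C_re^{Ckr^3}$. It follows that $u_j(x)\geq u_i(x)-Cr^3-C_r/k$.

For large $k$ we thus have $u_i\leq u_j+C_1r^3$ on the overlaps, for all $i,j$. In particular the zero sets of the $K_j$ define a global analytic set $Z$. Put
\[ \tilde u_j=u_j+(C_1+1)\,r\,(r^2-|z|^2). \]
If $x\in\partial B(a_j,2r)\cap B(a_i,r)$, then $\tilde u_j(x)\leq\tilde u_i(x)-3r^3$. Therefore
\[ v(x)=\rmax\{\tilde u_j(x):x\in B(a_j,2r)\},\qquad\eta=r^3, \]
is smooth outside $Z$. It differs from $u_j$ by at most $Cr^3$ on $B(a_j,2r)$, and $\Phi(\chi_v)\leq c+Cr$ by \eqref{local}. This proves (1) for small $r$.

For large $k$, the two bounds in (2) follow as in \cite{De} from the Ohsawa-Takegoshi theorem and the mean value inequality. In particular $Z\neq N$. Finally, the Bergman space of $B_j$ generates the multiplier ideal $\mathcal I(ku)$. On a modification where this ideal is locally generated by one function $s$, each $K_j/|s|^2$ is smooth and positive. Since $\rmax$ commutes with adding $k^{-1}\log|s|^2$, we get (3).
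\end{proof}

When $N=M$, the extra assumption on $u$ holds by \eqref{lower}. When $N=\tilde Y$, it can be arranged at the cost of an arbitrarily small increase of $c$, since for small $s>0$
\begin{equation}\label{kcurrent}
\chi_{u+s\phi_E}\geq(1-cs)\chi_u+s(\omega-\theta).
\end{equation}

We record one consequence. If $u\in C^\infty(M)$ and $\chi_u>0$, then
\begin{equation}\label{minF}
\min_MF(\chi_u)\leq\zeta(M).
\end{equation}
Indeed, take $v$ as in Proposition~\ref{reg} with $F(\chi_v)\leq\zeta(M)+\eps$. The function $u-v$ has a minimum outside $Z$, and there $\chi_u\geq\chi_v$.

\section{A priori estimates}\label{sec4}

In this section $M$ is any closed manifold of dimension $n\geq2$ with Hermitian metrics $\chi,\omega$. For use in Section~\ref{sec6} we treat the twisted equation of G.~Chen~\cite{GC},
\begin{equation}\label{tw}
F(\chi_u)+f\sigma=h,\qquad\sigma=\omega^n/\chi_u^n=y_1\cdots y_n.
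\end{equation}
Here $u,f,h$ are smooth, $\chi_u>0$, and for some $\Lambda>0$
\begin{equation}\label{range}
F(\chi_u)\leq\Lambda,\qquad f\geq-\delta,\qquad\delta=\frac1{2n\Lambda^{n-1}}.
\end{equation}
We assume that $\ul u\leq0$ is smooth outside a proper analytic set, tends to $-\infty$ along that set, and satisfies elsewhere
\begin{equation}\label{cone}
P(\chi_{\ul u})\leq h-\eps.
\end{equation}
Constants may depend on $M,\chi,\omega,\Lambda,\eps$ and $|f|_{C^2}$, but not on $\ul u$ or on derivatives of $h$.

Write $\fg=\chi_u$ and $W=\tr_\omega\fg$. At a given point we use an $\omega$-unitary frame in which $\fg$ is diagonal, with $\fg_{i\bar i}=1/y_i$. The linearization of \eqref{tw} is $-L$, where
\[ L(B)=\sum F^{i\bar i}B_{i\bar i},\qquad F^{i\bar i}=y_i^2+f\sigma y_i. \]
We write $Lz=L(\ddc z)$ and $|\nabla z|_L^2=\sum F^{i\bar i}|z_i|^2$. By \eqref{range},
\begin{equation}\label{small}
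\delta\sigma\leq\frac{y_1}{2n},\qquad \frac{y_i^2}2\leq F^{i\bar i}\leq C.
\end{equation}
The second derivative of $F+f\sigma$ in the direction of a matrix $B$ is
\begin{equation}\label{second}
\begin{aligned}
&\sum(F^{i\bar i}y_j+y_iy_j^2)|B_{i\bar j}|^2+f\sigma\Big|\sum y_iB_{i\bar i}\Big|^2\\
&\qquad\geq\sum F^{i\bar i}y_j|B_{i\bar j}|^2+\delta\sigma\Big|\sum y_iB_{i\bar i}\Big|^2.
\end{aligned}
\end{equation}
Here we used $\sum y_i^3|B_{i\bar i}|^2\geq\frac{y_1}n|\sum y_iB_{i\bar i}|^2$ and \eqref{small}. In particular the operator is convex on $\{F\leq\Lambda\}$.

We need a form of \cite[Lemma 2.1]{GL} which requires no upper bound on the subsolution.

\begin{lemma}\label{alg}
There is $R$ such that if $W\geq R$ and $P(B)\leq h-\eps/2$ at a point, then $L(B-\fg)\geq\eps/4$ there.
\end{lemma}

\begin{proof}
For $i\geq2$ we have $F^{i\bar i}\geq(1-Cy_1)y_i^2$ and $y_i^2B_{i\bar i}\geq2y_i-1/B_{i\bar i}$. Also $\sum_{i\geq2}1/B_{i\bar i}\leq P(B)$. So for small $y_1$,
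\[ L(B)\geq2P(\fg)-P(B)-Cy_1. \]
Both $L(\fg)$ and $h$ are at most $P(\fg)+Cy_1$. Hence $L(B-\fg)\geq\eps/2-Cy_1$, and it remains to note that $y_1\leq n/W$.
\end{proof}

The next estimate uses the Alexandrov-Bakelman-Pucci method, as in B\l ocki~\cite{Bl} and Sz\'ekelyhidi~\cite{Sz}. The parameter $t$ will give uniqueness.

\begin{proposition}\label{abp}
There is $\kappa>0$ with the following property. Let $0<t\leq1$ and $z=u-(1-t)u'-t\ul u$. If $t<1$, assume that $f=0$ and that $u'$ is smooth outside a proper analytic set, tends to $-\infty$ along it, and satisfies $F(\chi_{u'})\leq h+t\eps/8$ elsewhere. Then
\[ \operatorname{Vol}\{z\leq\min z+t\}\geq\kappa. \]
In particular, if $\sup u=0$ then $u\geq\ul u-C$.
\end{proposition}

\begin{proof}
By \eqref{lower} there is a uniform $\eps'>0$ such that $B=\chi_{\ul u}-\eps'\omega$ satisfies $P(B)\leq h-\eps/2$. We claim that
\begin{equation}\label{claim}
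\ddc z\geq-t\eps'\omega\ \mbox{ at a point implies }\ \ddc z\leq Ct\omega\ \mbox{ there}.
\end{equation}
Put $D=\ddc z+t\eps'\omega=\fg-(1-t)\chi_{u'}-tB\geq0$. If $t<1$, convexity gives $L(\fg-\chi_{u'})\leq F(\chi_{u'})-F(\fg)\leq t\eps/8$. So in all cases
\[ 0\leq L(D)\leq t\eps/8-tL(B-\fg). \]
By Lemma~\ref{alg}, $W\leq R$. Then $L$ is uniformly elliptic at the point, and $L(D)\leq t\eps/8+tL(\fg)\leq Ct$. This proves \eqref{claim}.

Take a coordinate ball $\{|x|\leq\rho\}$ of fixed radius centered at a minimum of $z$. Let $\tilde z=z/t+a|x|^2$, where $a>0$ is fixed with $a\,\ddc|x|^2\leq\eps'\omega$ and $a\rho^2\leq1$. For $|\xi|<a\rho/2$, the function $\tilde z-\xi\cdot x$ has an interior minimum. At such a point $\tilde z$ is smooth, $D\tilde z=\xi$, $D^2\tilde z\geq0$ and $z\leq\min z+t$. By \eqref{claim} the trace of $D^2\tilde z$ is bounded there, and hence so is its determinant. The area formula shows that these points fill a set of volume at least $\kappa$.

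Finally let $t=1$ and $\sup u=0$. Since $\chi_u>0$, we have the standard bound $\|u\|_{L^1}\leq C$. As $u\leq z\leq\min z+1$ on a set of volume $\kappa$, it follows that $\min z\geq-C$.
\end{proof}

\begin{proposition}\label{c2}
Let $z=u-\ul u+\mathrm{const}$. If $z\geq0$ and $|\Delta h|\leq C_0e^{C_0z}$, then $W\leq Ce^{Az}$, where $A$ and $C$ depend also on $C_0$.
\end{proposition}

\begin{proof}
We follow the computation in \cite[Sections 2 and 4]{GL}. Let $T$ be the torsion of the Chern connection of $\omega$. The commutation formulas are
\[ \fg_{i\bar jk}-T_{ik}^j\fg_{j\bar j}=\fg_{k\bar ji}+O(1), \]
\[ \fg_{k\bar ki\bar i}=\fg_{i\bar ik\bar k}-2\operatorname{Re}\sum_j\overline{T_{ik}^j}\,\fg_{i\bar jk}+O(W). \]
Differentiate \eqref{tw} twice and apply \eqref{second} with $B_{i\bar j}=\fg_{i\bar jk}$. The last term in \eqref{second} absorbs the term containing $\nabla f$, and we find
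\[ \sum_{i,k}F^{i\bar i}\fg_{i\bar ik\bar k}\geq\sum_{i,j,k}F^{i\bar i}y_j|\fg_{i\bar jk}|^2-C-|\Delta h|. \]
Now complete the square, keep the terms with $k=j$, and use the Schwarz inequality:
\[ \begin{aligned}
LW&\geq\sum_{i,j,k}F^{i\bar i}y_j|\fg_{k\bar ji}+O(1)|^2-CW-|\Delta h|\\
&\geq\frac1W\sum_iF^{i\bar i}|W_i+O(1)|^2-CW-|\Delta h|.
\end{aligned} \]
Therefore
\begin{equation}\label{logW}
L\log W\geq-\frac CW|\nabla\log W|_L-C-\frac{|\Delta h|}W.
\end{equation}

As in Phong and Sturm~\cite{PS}, consider $Q=\log W+\phi(z)$ with $\phi(z)=-Az+(1+z)^{-1}$. It has a maximum at a point where $\ul u$ is smooth. If $W\leq R$ there, then $Q\leq C$. Otherwise $Lz\leq-\eps/4$ by Lemma~\ref{alg}. Since $\nabla\log W=-\phi'\nabla z$ at this point, \eqref{logW} gives
\[ \begin{aligned}
0\geq LQ&\geq\frac{A\eps}4+\frac{2|\nabla z|_L^2}{(1+z)^3}-\frac{C(A+1)|\nabla z|_L}W-C-\frac{C_0e^{C_0z}}W\\
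&\geq\frac{A\eps}4-C-\frac{C(A+1)^2(1+z)^3}{W^2}-\frac{C_0e^{C_0z}}W.
\end{aligned} \]
Fix $A\geq C_0+2$ with $A\eps/4\geq C+1$. Then $W\leq C'e^{Az}$ at this point, so again $Q$ is bounded above.
\end{proof}

On a ball where $u$ and $W$ are bounded, $\fg$ is uniformly equivalent to $\omega$, and \eqref{tw} is uniformly elliptic and convex in $\fg$. If $h$ is bounded in $C^\infty$ there, the Evans-Krylov theorem in the form given in \cite{TWWY} yields an interior $C^{2,\alpha}$ bound. Schauder theory then bounds all derivatives.

For openness in the continuity method, note that $(v,b)\mapsto Lv+b$ maps $C^{2,\alpha}\times\mathbb R$ onto $C^\alpha$. Indeed $L$ has index zero, its kernel is the constants, and its range contains no positive function.

\begin{lemma}\label{exist}
Let $h$ and $\ul u$ be smooth on $M$, with $P(\chi_{\ul u})<h$. Suppose that no smooth $u$ satisfies $F(\chi_u)\leq h$. Then $F(\chi_u)=h+b$ for some smooth $u$ and some constant $b>0$.
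\end{lemma}

\begin{proof}
We use a path with two pieces; compare \cite{Sun,GS}. Let $h_0=F(\chi_{\ul u})$ and $h_2=h$. Choose a smooth $h_1$ with $P(\chi_{\ul u})<h_1\leq\min(h_0,h_2)$, and interpolate linearly to define $h_s$ for $0\leq s\leq2$. Consider $F(\chi_u)=h_s+b_s$, which is solved at $s=0$ by $\ul u$.

At a minimum of $u-\ul u$ we see that $b_s\leq\max h_0$. For $s\leq1$, a maximum of $u-\ul u$ gives $b_s\geq0$. For $s\geq1$ we have $h_s\leq h$, so $b_s>0$ by assumption. Thus \eqref{range} and \eqref{cone} hold uniformly along the path, and the continuity method applies.
\end{proof}

\section{Existence and uniqueness}\label{sec5}

Write $\zeta=\zeta(M)$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Fix $c'$ with $\zeta'(M)<c'<\zeta$. By Lemma~\ref{dual} and Proposition~\ref{reg}, there are $\eps>0$, a proper analytic set $Z$, and $u_0\leq0$ smooth outside $Z$ and tending to $-\infty$ at $Z$, such that $P(\chi_{u_0})\leq c'-2\eps$. By \eqref{lower}, for small $\tau>0$ the function $\ul u=u_0+\tau\psi_Z$ satisfies $P(\chi_{\ul u})\leq c'-\eps$.

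{\em Approximate solutions.} Let $\vartheta\geq0$ be smooth, equal to $\max F(\chi)$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $h_j=\vartheta(je^{\psi_Z})$. These functions are uniformly bounded and vanish on any compact subset of $M\setminus Z$ for large $j$. Moreover
\begin{equation}\label{hj}
|\Delta h_j|\leq Ce^{-2\psi_Z}.
\end{equation}
For $m$ large depending on $j$, the smooth function $\rmax(u_0,-m)$ equals $u_0$ outside $\{je^{\psi_Z}<1\}$. So it satisfies $P<c'+h_j$ on $M$.

If a smooth function satisfies $F(\chi_u)\leq c+h_j$, then for every Gauduchon form
\begin{equation}\label{test}
\int\chi\wedge G\geq\int\frac{F^*(G)}{c+h_j}.
\end{equation}
As $c'<\zeta$, this is impossible for $c=c'$ and large $j$. Lemma~\ref{exist} therefore gives smooth functions $v_j$ and constants $c_j>c'$ with
\[ F(\chi_{v_j})=c_j+h_j,\qquad\sup v_j=0. \]
By \eqref{minF}, $c_j\leq\zeta$. By \eqref{test}, $\liminf c_j\geq\zeta$. Hence $c_j\to\zeta$.

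{\em Existence.} Proposition~\ref{abp}, applied with the subsolution $u_0$, gives $v_j\geq u_0-C$. So $z=v_j-\ul u+C\geq-\tau\psi_Z\geq0$, and \eqref{hj} gives $|\Delta h_j|\leq Ce^{2z/\tau}$. By Proposition~\ref{c2},
\[ \tr_\omega\chi_{v_j}\leq Ce^{-A\ul u} \]
uniformly in $j$. A subsequence thus converges in $L^1(M)$, and smoothly on compact subsets of $M\setminus Z$, to a function $v$. We have $\chi_v\geq0$ on $M$ and $F(\chi_v)=\zeta$ on $M\setminus Z$.

{\em Uniqueness.} Let $u\in\cS_\zeta(F)$. With $\kappa$ as in Proposition~\ref{abp}, fix a compact set $K\subset M\setminus Z$ whose complement has volume less than $\kappa$. For $0<t<1$ let $u'$ be a regularization of $u$ given by Proposition~\ref{reg}, with error $\min(t,t\eps/16)$. Choose $j=j(t)\geq1/t$ in our subsequence with $c_j\geq\zeta-t\eps/16$. Then Proposition~\ref{abp} applies to $z=v_j-(1-t)u'-tu_0$. It gives a point $x_t\in K$ with $z(x_t)\leq\min z+t$. By Proposition~\ref{reg}(2), for each $x\notin Z$ with $u(x)>-\infty$,
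\[ v_j(x_t)-(1-t)\sup_{B(x_t,t)}u\leq v_j(x)-(1-t)u(x)-tu_0(x)+3t. \]
Let $t\to0$ along a sequence for which $x_t\to x_*\in K$. By upper semicontinuity, $(v-u)(x_*)\leq(v-u)(x)$. So $u-v$ attains its maximum over $M\setminus Z$.

Let $L$ be the linearized operator at $\chi_v$. By convexity, in the sense of distributions on $M\setminus Z$,
\[ L(u-v)\geq L((\chi_u)_{ac}-\chi_v)\geq F(\chi_v)-F((\chi_u)_{ac})\geq0. \]
The operator $L$ is elliptic with smooth coefficients, $u-v$ is locally quasi-psh, and $M\setminus Z$ is connected. By the strong maximum principle $u-v$ is constant.
\end{proof}

To remove the poles of a subsolution we use an induction modeled on P\u aun's \cite{Pa}.

\begin{lemma}\label{glue}
Let $Z\subset M$ be a proper analytic set, and suppose that $\zeta(Y)<c$ for all subvarieties $Y\subset Z$. Then there is a smooth function $\varphi$ on a neighborhood of $Z$ with $F(\chi_\varphi)<c$.
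\end{lemma}

\begin{proof}
By Noetherian induction we may assume the result for all analytic sets strictly contained in $Z$. Near an isolated point of $Z$ we can take a large multiple of $|z|^2$. So let $Y$ be a component of positive dimension.

By Lemma~\ref{dual}, \eqref{kcurrent} and Proposition~\ref{reg}, there is a function $v$ on $\tilde Y$ with poles along a proper analytic set, such that $\sup F(\chi_v)<c$ and $\chi_v$ dominates a Hermitian metric. Let $Z'\subsetneq Z$ be the union of the image of the poles, the other components of $Z$, and the subset of $Y$ over which $\pi$ is not an isomorphism. Add to $v$ a small multiple of the function (b) associated with the preimage of $Z'$ in $\tilde Y$. Then $v$ is a smooth function on the manifold $Y_0=Z\setminus Z'$. It tends to $-\infty$ at $Z'$, and $F(\chi_v)<c$ on $Y_0$, the trace being taken on $TY_0$.

Extend $v$ smoothly to $M\setminus Z'$. Choose a smooth $\rho\geq0$ on $M\setminus Z'$ which vanishes on $Y_0$ and whose complex Hessian along $Y_0$ is positive in the normal directions. At a point of $Y_0$ the form $\chi_v+a\,\ddc\rho$ is positive for large $a$. As $a\to\infty$, its value under $F$ tends to the trace on $TY_0$. Note that $\ddc(a\rho)=a\,\ddc\rho$ along $Y_0$ for any smooth function $a$. Taking this function large enough, we obtain an extension $\tilde v=v+a\rho$ with $F(\chi_{\tilde v})<c$ near $Y_0$.

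By induction there is a function $\varphi'$ with $F(\chi_{\varphi'})<c$ near the closure of a neighborhood $U$ of $Z'$. Choose $m$ so that $\tilde v>\varphi'-m+3$ on $Y\cap\partial U$. Then choose a neighborhood $U'\Subset U$ of $Z'$ with $\tilde v<\varphi'-m-3$ on $Y_0\cap\overline{U'}$. Define $\varphi$ to be $\varphi'-m$ in $U'$, $\rmax(\tilde v,\varphi'-m)$ in $U\setminus U'$, and $\tilde v$ outside $U$. On a small enough neighborhood of $Z$ these definitions fit together smoothly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
The trace does not increase on restriction to a subspace. So if $F(\chi_{\ul u})<c$, Lemma~\ref{dual} gives $\zeta(Y)\leq\max F(\chi_{\ul u})<c$ for all $Y$.

Conversely, suppose $\zeta(Y)<c$ for all $Y$. By Lemma~\ref{dual} and Proposition~\ref{reg} there is $v$ with poles along some $Z$ and $F(\chi_v)<c$ outside $Z$. Let $\varphi$ be given by Lemma~\ref{glue}. For large $m$, the function $\rmax(v,\varphi-m)$ equals $v$ near the boundary of a small neighborhood of $Z$, and equals $\varphi-m$ near $Z$. Extended by $v$, it is the required $\ul u$.

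By the first paragraph, the sup-slope is at least every $\zeta(Y)$. If it were strictly larger than each of them, the second paragraph with $c$ equal to the sup-slope would contradict its definition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $u$ be a smooth solution. Then $\zeta\leq c$ by Lemma~\ref{dual} and $c\leq\zeta$ by \eqref{minF}. The trace of $\omega$ with respect to $\chi_u$ on a proper subspace is at most $P(\chi_u)$. Hence $\zeta'(M)$, and $\zeta(Y)$ for every $Y\neq M$, are at most $\max P(\chi_u)<c$.

Conversely, assume the inequalities. By \eqref{gap} there is $v$ with poles along some $Z$ and $P(\chi_v)<\zeta$ outside $Z$. Glue it as above to the function given by Lemma~\ref{glue} with $c=\zeta$. Since $P\leq F$, we get a smooth $\ul u$ with $P(\chi_{\ul u})<c'$ for some $c'<\zeta$. By Lemma~\ref{dual} no smooth $u$ satisfies $F(\chi_u)\leq c'$. Lemma~\ref{exist} with $h=c'$ now gives a smooth solution.
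\end{proof}

\section{The numerical criterion}\label{sec6}

From now on we assume \eqref{closed}. Given that $\chi$ and $\omega$ are $\ddc$-closed, the other two conditions say that
\[ \partial\chi\wedge\bar\partial\chi=0,\qquad \partial\chi\wedge\bar\partial\omega+\partial\omega\wedge\bar\partial\chi=0. \]
So \eqref{closed} is preserved by pullback and by adding closed $(1,1)$ forms to $\chi$ and $\omega$. It implies $\ddc(\chi^k)=\ddc(\chi^k\wedge\omega)=0$ for all $k$. By Stokes' theorem, on a compact manifold of dimension $p$ the integrals of $\chi_u^p$ and $\chi_u^{p-1}\wedge\omega$ are then independent of $u$.

The first lemma adapts the Schwarz inequality argument of Chiose~\cite{Chi} and Popovici~\cite{Po}.

\begin{lemma}\label{upper}
For every subvariety $Y\subseteq M$ we have $\zeta(Y)\leq\mu(Y)$.
\end{lemma}

\begin{proof}
On $\tilde Y$, the form $\chi^s=\chi-s\theta$ is a Hermitian metric for small $s>0$. Let $G$ be a Gauduchon form and $\nu\geq F^*(G)$ a smooth positive volume form. By the theorem of Tosatti and Weinkove~\cite{TW}, there are a metric $T=\chi^s+\ddc u$ and a constant $a>0$ with $T^p=a\nu$. Here $a=\int(\chi^s)^p/\int\nu$. Since $F(T)\,T\wedge G\geq F^*(G)$,
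\[ \begin{aligned}
\int\chi^s\wedge G\ \cdot\ p\int(\chi^s)^{p-1}\wedge\omega
&=\int T\wedge G\int F(T)\,T^p\\
&\geq\Big(\int\sqrt{F^*(G)\,T^p}\Big)^2\geq a\Big(\int F^*(G)\Big)^2.
\end{aligned} \]
Let $\int\nu\to\int F^*(G)$, and then $s\to0$.
\end{proof}

\begin{proposition}\label{gapprop}
With $\zeta=\zeta(M)$ we have
\[ \zeta'(M)\leq\zeta-\frac1{2n(4\zeta)^{n-1}}\,\frac{\int_M\omega^n}{\int_M\chi^n}. \]
\end{proposition}

\begin{proof}
Let $\Lambda=4\zeta$, let $\delta$ be as in \eqref{range}, and fix $\zeta<c_1<c<2\zeta$.

{\em A smooth subsolution on a modification.} Take $v$ from Proposition~\ref{reg} with $F(\chi_v)\leq c_1$, and let $\pi:\tilde M\to M$ be the modification in part (3). Then $\pi^*\chi_v$, restricted to the complement of the poles, extends to a smooth form $\tilde\chi\geq\pi^*\omega/c_1$. The difference $\tilde\chi-\pi^*\chi$ is closed. For any Gauduchon form $G$ on $M$,
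\begin{equation}\label{masses}
\int\tilde\chi\wedge\pi^*G\leq\int\chi\wedge G,\qquad\int\tilde\chi^n\leq\int\chi^n.
\end{equation}
To see this, integrate the metrics given by the smooth potentials $\rmax(v,-m)$ and let $m\to\infty$.

Put $g=\pi^*\omega-\theta>0$. For small $s>0$ define
\[ \begin{aligned}
\hat\chi&=\tilde\chi-s\theta\geq(1-c_1s)\tilde\chi+sg,\\
\hat\omega&=\pi^*\omega-s^2\theta=(1-s^2)\pi^*\omega+s^2g.
\end{aligned} \]
These are Hermitian metrics satisfying \eqref{closed}. Let $\hat F$ and $\hat P$ be the functions defined by $\hat\omega$. For small $s$,
\[ \hat F(\hat\chi)\leq\frac{c_1}{1-c_1s}+ns<c. \]

{\em The twisted equation.} Let $\nu$ be a smooth positive volume form on $\tilde M$ of mass one. Define $f_0>0$ and $f_1\geq-\delta$ by
\[ f_0\hat\omega^n=c\hat\chi^n-n\hat\chi^{n-1}\wedge\hat\omega,\qquad f_1\hat\omega^n=a\nu-\delta\hat\omega^n. \]
The constant $a$ is chosen so that the two forms have the same integral. Thus $a\geq\delta\int\hat\omega^n$. For $f_t=(1-t)f_0+tf_1$ consider
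\[ \hat F(T)+f_t\frac{\hat\omega^n}{T^n}=c+b_t,\qquad T=\hat\chi+\ddc u>0,\quad\hat F(T)<\Lambda. \]
At $t=0$ this is solved by $u=0$, and the set of $t$ for which it is solvable is open. Multiplying by $T^n$ and integrating shows that $b_t=0$. By \eqref{small}, a solution has $\hat F(T)\leq4c/3<\Lambda$. Since $\hat P(\hat\chi)<c$, the estimates of Section~\ref{sec4} hold with $\ul u=0$. So there is a solution $T$ at $t=1$.

By \eqref{small} again,
\[ c-\hat P(T)=y_1+f_1\frac{\hat\omega^n}{T^n}\geq\frac{a\nu}{T^n}. \]
Integrating against $\nu$ and using the Schwarz inequality, we obtain
\begin{equation}\label{avg}
\int\hat P(T)\,\nu\leq c-\frac a{\int T^n}\leq c-\kappa_s,\qquad\kappa_s=\delta\,\frac{\int\hat\omega^n}{\int\hat\chi^n}.
\end{equation}
The number $\kappa_s$ does not depend on $\nu$.

{\em Conclusion.} Let $G$ be a Gauduchon form on $M$. Put $I=\int P^*(G)$ and $\nu_0=\pi^*P^*(G)/I$. Since $\hat\omega\geq(1-s^2)\pi^*\omega$, we have
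\[ \hat P(T)\,T\wedge\pi^*G\geq(1-s^2)\,I\,\nu_0. \]
By Jensen's inequality, \eqref{avg} and $\hat P(T)\leq c$,
\[ \int\hat\chi\wedge\pi^*G=\int T\wedge\pi^*G\geq\frac{(1-s^2)I}{\int\hat P(T)\,\nu_0}\geq\frac{(1-s^2)I}{c-\kappa_s+c\|\nu-\nu_0\|_{L^1}}. \]
Let $\nu\to\nu_0$ in $L^1$, and then $s\to0$. By \eqref{masses},
\[ I\leq\Big(c-\delta\,\frac{\int\omega^n}{\int\chi^n}\Big)\int\chi\wedge G. \]
Take the supremum over $G$ and let $c\to\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Proposition~\ref{gapprop} gives \eqref{gap}.

If $u$ is a smooth solution, integration over $M$ gives $c=\mu(M)$. Integration over a subvariety $Y\neq M$ gives $\mu(Y)\leq\max P(\chi_u)<c$.

Conversely, suppose $\mu(Y)<\mu(M)$ for all $Y\neq M$. By Lemma~\ref{upper}, $\zeta(Y)<\mu(M)$ for these $Y$, and $\zeta(M)\leq\mu(M)$. If the last inequality were strict, Theorem~\ref{thm4} would give a smooth $\ul u$ with $F(\chi_{\ul u})<\mu(M)$. This is impossible, because the mean of $F(\chi_{\ul u})$ with respect to $\chi_{\ul u}^n$ is $\mu(M)$. Hence $\zeta(M)=\mu(M)$, and Theorem~\ref{thm1} applies.
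\end{proof}

\end{document}
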